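\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\symdiff}{\mathbin{\triangle}}
\DeclareMathOperator{\Per}{Per}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Vertical perimeter via averaged gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naor and Young proved that if $k\ge 2$, then the vertical perimeter of a finite subset of the discrete Heisenberg group $\H_\Z^{2k+1}$ is at most a universal constant multiple of $1/k$ times its horizontal perimeter. We give a short, self-contained proof of this theorem. When the horizontal gradient of a function is averaged over larger and larger balls, its $L_1$ norm decreases. By the triangle inequality in the plane, the decrease of the squared norm controls the square of the part of the gradient that is orthogonal to its local mean direction, so the required sum over scales telescopes. When $k\ge 2$, this part of the gradient determines the vertical increments of the function once they are averaged along a transversal segment. For a set, that last average is removed by counting short intervals on lines. No corona decomposition, Lipschitz graph, compactness argument or representation theory is used.
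\end{abstract}

\maketitle

\section{Introduction}

The theorem that we prove concerns finite subsets of a discrete group. We state it in that form first, and pass to the continuous group for the proof.

For $k\in\N$, let $\H_\Z^{2k+1}$ be the group with generators $a_1,b_1,\ldots,a_k,b_k,c$ in which $[a_i,b_i]=c$ for each $i$ and all other pairs of generators commute. Here $[g,h]=ghg^{-1}h^{-1}$. Each element can be written in exactly one way as $a_1^{x_1}b_1^{y_1}\cdots a_k^{x_k}b_k^{y_k}c^z$ with integer exponents. Put $\mathfrak{S}_k=\{a_1^{\pm1},b_1^{\pm1},\ldots,a_k^{\pm1},b_k^{\pm1}\}$.

\begin{defn}[Discrete perimeters]
For a finite set $\Omega\subseteq\H_\Z^{2k+1}$ and $t\in\N$, write
\begin{align*}
\partial_\hh\Omega&=\{(x,y):\ x\in\Omega,\ y\notin\Omega,\ x^{-1}y\in\mathfrak{S}_k\},\\
\partial_\vv^t\Omega&=\{(x,y):\ x\in\Omega,\ y\notin\Omega,\ x^{-1}y\in\{c^t,c^{-t}\}\}.
\end{align*}
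The \emph{horizontal perimeter} of $\Omega$ is $|\partial_\hh\Omega|$, and its \emph{vertical perimeter} is
$$
|\partial_\vv\Omega|=\bigg(\sum_{t=1}^\infty\frac{|\partial_\vv^t\Omega|^2}{t^2}\bigg)^{\frac12}.
$$
\end{defn}

\begin{thm}[Naor--Young~\cite{NY18}]\label{thm:discrete}
If $k\ge2$ and $\Omega\subseteq\H_\Z^{2k+1}$ is finite, then $|\partial_\vv\Omega|\lesssim\frac1k|\partial_\hh\Omega|$.
\end{thm}

\subsubsection*{Asymptotic notation}
We write $\alpha\lesssim\beta$ if $\alpha\le C\beta$ for a universal constant $C$. A subscript on $\lesssim$ names a parameter on which the constant may depend.

\medskip

The question goes back to~\cite[Section~4]{LaN14}, and the only earlier proof that we know of is the one in~\cite{NY18}. That proof cuts a set into Ahlfors regular pieces and builds an intrinsic corona decomposition of each piece, using the classification of monotone sets from~\cite{CK10b}. It then treats the resulting intrinsic Lipschitz graphs with an $L_2$ inequality that was obtained in~\cite{ANT13} by representation theory. The proof below uses none of these steps and quotes no result beyond basic real analysis. The ideas that it does borrow are identified in Section~\ref{sec:history}.

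\subsection{Embeddings and Sparsest Cut}
As shown in~\cite{NY18}, the case $k=2$ of Theorem~\ref{thm:discrete} implies that the word ball of radius $n\ge 2$ in $\H^5_\Z$ cannot be embedded into $L_1$ with distortion smaller than a constant multiple of $\sqrt{\log n}$. Together with~\cite{LeN06}, this gives a lower bound of the same order on the integrality gap of the Goemans--Linial relaxation of Sparsest Cut on $n$ points. Both bounds are sharp; for the second, see~\cite{CNR25}. These deductions from Theorem~\ref{thm:discrete} are short, and we do not repeat them.

\subsection*{Roadmap}
Section~\ref{sec:continuous} fixes notation and states a continuous inequality, to which Section~\ref{sec:reductions} reduces Theorem~\ref{thm:discrete}. Section~\ref{sec:overview} explains the argument and splits that inequality into two propositions. The first is proved in Sections~\ref{sec:direction} and~\ref{sec:tangential}, and the second in Section~\ref{sec:lines}. Section~\ref{sec:history} discusses related work.

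\section{The continuous setting}\label{sec:continuous}

\subsection{The group}
Let $\H=\R^4\times\R$, with the product
$$
(u,z)\cdot(u',z')=\Big(u+u',\,z+z'+\tfrac12\omega(u,u')\Big),\qquad \omega(u,u')=u_1u_2'-u_2u_1'+u_3u_4'-u_4u_3'.
$$
The identity element is $\0$, and the inverse of $x$ is $-x$. We identify $u\in\R^4$ with $(u,0)$, denote the standard basis of $\R^4$ by $e_1,\ldots,e_4$, and write $Z^t=(0,t)$ for the central elements, with $Z=Z^1$. Left and right translations are affine maps that preserve Lebesgue measure. The measure of $E$ is denoted $|E|$, and $\|\cdot\|_1$ is the $L_1$ norm. Vectors in $\R^4$ are measured in the Euclidean norm.

Put $\varrho(u,z)=\max\{|u|,\sqrt{|z|}\}$ and $B_r=\{\varrho\le r\}$. Since $|\omega(u,u')|\le|u||u'|$, we have
$$
B_r^{-1}=B_r,\qquad B_rB_s\subseteq B_{r+s},\qquad |B_r|=r^6|B_1|.
$$
For $w\in\R^4$ and smooth $f:\H\to\R$, the left-invariant derivative in direction $w$ at $x=(u,z)$ is
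$$
X_wf(x)=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}f(x\cdot sw)=\sum_{i=1}^4w_i\partial_if(x)+\tfrac12\omega(u,w)\partial_zf(x).
$$
Write $X_i=X_{e_i}$ and $\nabla f=(X_1f,\ldots,X_4f)$. Then $X_wf=\langle w,\nabla f\rangle$ and $X_1X_2-X_2X_1=\partial_z$.

\subsection{Averages}
For $K\in L_1(\H)$ and a scalar or vector-valued function $F$, set
$$
T_KF(x)=\int_\H K(y)F(xy)\ud y,\qquad A_rF(x)=\fint_{B_r}F(xy)\ud y.
$$
The operator $A_r$ preserves integrals and does not increase $L_1$ norms. A change of variables and the symmetry of $B_r$ give $T_KA_r=T_{A_rK}$. If $K$ is supported in $B_s$, then by Fubini's theorem
\begin{equation}\label{eq:local young}
\int_{xB_r}|T_KF|\le\|K\|_1\int_{xB_{r+s}}|F|.
\end{equation}

\subsection{Lines and perimeter}
For $j\in\{1,2,3,4\}$, a \emph{$j$-line} is a curve $s\mapsto x\cdot se_j$. It is a straight line in $\R^5$, and we measure length on it by the parameter $s$. Let $N_j=\{(u,z):u_j=0\}$. The map $(g,s)\mapsto g\cdot se_j$ is a measure-preserving bijection from $N_j\times\R$ onto $\H$, so Lebesgue measure on $N_j$ gives a measure on the set of $j$-lines.

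Call $E\subseteq\H$ \emph{polyhedral} if it is a finite union of bounded sets, each defined by finitely many strict or non-strict affine inequalities. The restriction of $\one_E$ to a line is then a step function. Its \emph{jumps} are the points at which the two one-sided limits differ, and its \emph{runs} are the bounded intervals between consecutive jumps. Define
$$
\Per(E)=\sum_{j=1}^4\int_{N_j}\#\{\text{jumps of $\one_E$ on the $j$-line through $g$}\}\ud g.
$$
The sets and counting functions that we form from jumps and runs are semialgebraic, hence measurable. Arguing one line at a time gives
\begin{equation}\label{eq:translate}
\int_\H|\one_E(x\cdot se_j)-\one_E(x)|\ud x\le|s|\Per(E).
\end{equation}

\subsection{Vertical perimeter}
For a function $\alpha:[1,\infty)\to\R$, define the norm
$$
\|\alpha\|_*=\bigg(\sum_{l=0}^\infty\ \sup_{4^l\le r\le4^{l+1}}\frac{\alpha(r)^2}{r^2}\bigg)^{\frac12}.
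$$
Note that $\|\alpha\|_*\lesssim\sup|\alpha|$. For $E\subseteq\H$, put $\vv_E(r)=|E\symdiff EZ^{r^2}|$.

\begin{thm}\label{thm:continuous}
Every polyhedral set $E\subseteq\H$ satisfies $\|\vv_E\|_*\lesssim\Per(E)$.
\end{thm}

\section{Initial reductions}\label{sec:reductions}

Here we deduce Theorem~\ref{thm:discrete} from Theorem~\ref{thm:continuous}.

\subsection{From continuous to discrete}
Sending $a_1,b_1,a_2,b_2,c$ to $e_1,e_2,e_3,e_4,Z$ identifies $\H_\Z^5$ with the subgroup
$$
\Big\{(u,z):\ u\in\Z^4,\ z\in\tfrac12(u_1u_2+u_3u_4)+\Z\Big\}
$$
of $\H$. The left translates of $Q=[0,1)^5$ by this subgroup form a locally finite partition of $\H$ into parallelepipeds of volume $1$. Given a finite $\Omega\subseteq\H_\Z^5$, let $E=\Omega Q$. This set is polyhedral. As $Z$ is central, for $t\in\N$ we have
$$
\vv_E(\sqrt t)=|\Omega\symdiff\Omega c^t|=|\partial_\vv^t\Omega|.
$$
Grouping the terms with $16^l\le t<16^{l+1}$ therefore gives $|\partial_\vv\Omega|^2\le15\|\vv_E\|_*^2$.

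Let $\Omega'$ be the set of $\gamma\in\Omega$ such that $\gamma\overline Q$ meets $\gamma'\overline Q$ for some $\gamma'\in\H_\Z^5\setminus\Omega$. In this situation $\gamma^{-1}\gamma'$ lies in a fixed finite set. So $\gamma$ is joined to $\gamma'$ by a path of bounded length in the Cayley graph, and this path contains a pair from $\partial_\hh\Omega$. Hence $|\Omega'|\lesssim|\partial_\hh\Omega|$.

Every jump of $\one_E$ on a $j$-line $L$ is one of the two endpoints of a segment $L\cap\gamma Q$ with $\gamma\in\Omega'$. The $j$-lines that meet $\gamma Q$ have bounded measure, because each of them spends length at least $1$ in the set $\gamma Q\cdot[0,1]e_j$, whose volume does not depend on $\gamma$. Thus $\Per(E)\lesssim|\Omega'|\lesssim|\partial_\hh\Omega|$, and Theorem~\ref{thm:continuous} yields the case $k=2$ of Theorem~\ref{thm:discrete}.

\subsection{From low dimension to high dimension}
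Let $k\ge2$, let $\Omega\subseteq\H_\Z^{2k+1}$ be finite, and fix $1\le i\le\lfloor k/2\rfloor$. The elements $a_{2i-1},b_{2i-1},a_{2i},b_{2i}$ generate a copy $\mathbb G_i$ of $\H_\Z^5$ that contains $c$. As $g$ runs over representatives of the left cosets of $\mathbb G_i$, put $\Omega_g=g^{-1}\Omega\cap\mathbb G_i$, and compute the boundaries of $\Omega_g$ inside $\mathbb G_i$. Then $|\partial_\vv^t\Omega|=\sum_g|\partial_\vv^t\Omega_g|$. By the triangle inequality in $\ell_2$ and the case $k=2$,
$$
|\partial_\vv\Omega|\le\sum_g|\partial_\vv\Omega_g|\lesssim\sum_g|\partial_\hh\Omega_g|=\big|\{(x,y)\in\partial_\hh\Omega:\ x^{-1}y\in\mathbb G_i\}\big|.
$$
The sets on the right are disjoint for distinct $i$. Summing over $i$ gives $\lfloor k/2\rfloor|\partial_\vv\Omega|\lesssim|\partial_\hh\Omega|$, which is Theorem~\ref{thm:discrete}.

\section{Proof overview}\label{sec:overview}

Suppose that on some ball $\nabla f$ is everywhere parallel to a fixed vector $\nu\in\R^4$. The hyperplane $\nu^\perp$ contains two vectors whose symplectic product is $1$, so $\partial_z$ is a commutator of two derivatives that annihilate $f$. Hence $f$ has no vertical increments there. We make this observation quantitative in three steps.

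First, at each point and scale we take $\nu$ to be the direction of an average of $\nabla f$. We show that the component of $\nabla f$ orthogonal to $\nu$ is square-summable over scales, provided that it is tested against kernels with some H\"older regularity (Section~\ref{sec:direction}). Second, we write a vertical increment as an integral of derivatives in directions from $\nu^\perp$. The kernel in such a formula lives on a hyperplane, but it acquires the required regularity when we average along a segment transversal to that hyperplane (Section~\ref{sec:tangential}). Third, if $f$ is the indicator of a set, then $f$ is nearly monotone on most segments, so that averaging along them loses little (Section~\ref{sec:lines}).

To state this precisely, fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define
$$
D_rf(x)=f\big(xZ^{r^2}\big)-f(x),\qquad M_{j,r}F(x)=\int_\R\chi(s)F(x\cdot rse_j)\ud s,
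$$
and
$$
\Lambda_f(r)=\int_\H\ \min_{1\le j\le4}A_{5r}\big(|M_{j,r}D_rf|\big)(x)\ud x.
$$
The minimum lets us choose the direction of the segment separately on each ball. The first two steps give the following estimate.

\begin{prop}\label{prop:smooth}
Every smooth compactly supported $f:\H\to\R$ satisfies $\|\Lambda_f\|_*\lesssim\|\nabla f\|_1$.
\end{prop}

The third step gives the following one.

\begin{prop}\label{prop:sets}
Every polyhedral set $E\subseteq\H$ satisfies $\|\vv_E\|_*\lesssim\|\Lambda_{\one_E}\|_*+\Per(E)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:continuous} assuming Propositions~\ref{prop:smooth} and~\ref{prop:sets}]
Let $f_\varepsilon(x)=\int\phi_\varepsilon(y)\one_E(yx)\ud y$, where $\phi_\varepsilon$ is a smooth probability density supported in $B_\varepsilon$. Then $f_\varepsilon$ is smooth and compactly supported, and $f_\varepsilon\to\one_E$ in $L_1$ as $\varepsilon\to0$. Left and right translations commute, so \eqref{eq:translate} holds with $f_\varepsilon$ in place of $\one_E$ on its left side. Thus $\|X_jf_\varepsilon\|_1\le\Per(E)$ for each $j$, and Proposition~\ref{prop:smooth} gives $\|\Lambda_{f_\varepsilon}\|_*\lesssim\Per(E)$. For every $r$,
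$$
|\Lambda_{f_\varepsilon}(r)-\Lambda_{\one_E}(r)|\le\sum_{j=1}^4\|M_{j,r}D_r(f_\varepsilon-\one_E)\|_1\lesssim\|f_\varepsilon-\one_E\|_1.
$$
Letting $\varepsilon\to0$ gives $\|\Lambda_{\one_E}\|_*\lesssim\Per(E)$. Now apply Proposition~\ref{prop:sets}.
\end{proof}

\section{Averaged vector fields are close to a fixed direction}\label{sec:direction}

The result of this section holds for arbitrary vector fields, whether or not they are gradients.

\begin{defn}
A function $K\in L_1(\H)$ is a \emph{$(C,r)$-kernel} if it is supported in $B_{Cr}$, it satisfies $\|K\|_1\le C$, and
$$
\forall\,y\in\H,\qquad\int_\H|K(xy)-K(x)|\ud x\le C\sqrt{\frac{\varrho(y)}{r}}.
$$
\end{defn}

\begin{lemma}\label{lem:direction}
Let $C\ge1$, and let $V:\H\to\R^4$ be continuous and compactly supported. There are unit vector fields $\nu_l:\H\to\R^4$ and nonnegative functions $G_l\in L_1(\H)$, for $l=0,1,2,\ldots$, such that
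\begin{equation}\label{eq:G summable}
\sum_{l=0}^\infty\|G_l\|_1^2\lesssim\|V\|_1^2
\end{equation}
and the following holds. If $x\in\H$, $r\in[4^l,4^{l+1}]$, $K$ is a $(C,r)$-kernel, and $w\in\R^4$ is orthogonal to $\nu_l(x)$, then
\begin{equation}\label{eq:G controls}
A_{5r}\big(|T_K\langle w,V\rangle|\big)(x)\lesssim_C|w|\,G_l(x).
\end{equation}
\end{lemma}

\begin{proof}
Put $V_0=V$ and $V_m=A_{4^m}V_{m-1}$ for $m\ge1$. The norms $\|V_m\|_1$ are nonincreasing, so the numbers
$$
\delta_m=\sqrt{\|V_{m-1}\|_1^2-\|V_m\|_1^2}
$$
are well defined and satisfy $\sum_{m\ge1}\delta_m^2\le\|V\|_1^2$.

Let $l_0$ be the least integer with $4^{l_0-2}\ge C+5$. Given $l$, write $n=l+l_0$. Let $\nu_l(x)=V_n(x)/|V_n(x)|$, with $\nu_l(x)=e_1$ where $V_n(x)=0$. Let $P_x$ be the orthogonal projection of $\R^4$ onto $\nu_l(x)^\perp$. Define
$$
g_m(x)=\fint_{B_{4^n/2}}|P_xV_m(xy)|\ud y\quad(0\le m<n),\qquad\qquad G_l=\sum_{m=0}^{n-1}2^{m-n}g_m.
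$$

\emph{Proof of \eqref{eq:G summable}.}
Fix $m<n$. Let $\mu$ be the law of the product $y_ny_{n-1}\cdots y_{m+1}$, where the $y_i$ are independent and $y_i$ is uniform on $B_{4^i}$. Then $V_n(x)=\int V_m(xy)\ud\mu(y)$. The planar vector
$$
\big(\langle V_m(xy),\nu_l(x)\rangle,\ |P_xV_m(xy)|\big)\in\R^2
$$
has length $|V_m(xy)|$. Integrate it with respect to $\mathrm d\mu(y)\ud x$. Its first coordinate integrates to $\|V_n\|_1$, and its length integrates to $\|V_m\|_1$. The triangle inequality in $\R^2$ therefore gives
\begin{equation}\label{eq:pythagoras}
\|V_n\|_1^2+\bigg(\iint|P_xV_m(xy)|\ud\mu(y)\ud x\bigg)^2\le\|V_m\|_1^2.
\end{equation}
The product $y'=y_{n-1}\cdots y_{m+1}$, which is $\0$ if $m=n-1$, lies in $B_{4^n/3}$. Conditionally on $y'$, the point $y_ny'$ is uniform on $B_{4^n}y'$, and this set contains $B_{4^n/2}$. So $\mu$ is at least $2^{-6}$ times the uniform probability measure on $B_{4^n/2}$. By \eqref{eq:pythagoras},
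$$
\|g_m\|_1\le64\sqrt{\|V_m\|_1^2-\|V_n\|_1^2}\le64(\delta_{m+1}+\cdots+\delta_n).
$$
Consequently $\|G_l\|_1\le64\sum_{i=1}^{n}2^{i-n}\delta_i$. Convolution with a geometric sequence is bounded on $\ell_2$, so \eqref{eq:G summable} follows.

\emph{Proof of \eqref{eq:G controls}.}
We have $V=V_{n-1}+\sum_{m=0}^{n-2}(V_m-A_{4^{m+1}}V_m)$. Since $T_KA_s=T_{A_sK}$, it follows that
$$
T_KV=\sum_{m=0}^{n-1}T_{K_m}V_m,\qquad\text{where}\quad K_{n-1}=K\quad\text{and}\quad K_m=K-A_{4^{m+1}}K\ \ (m\le n-2).
$$
Each $K_m$ is supported in $B_{Cr+4^{n-1}}$, and the definition of a $(C,r)$-kernel gives $\|K_m\|_1\lesssim_C2^{m-n}$. By the choice of $l_0$ we have $5r+Cr+4^{n-1}\le4^n/2$. Hence \eqref{eq:local young} gives
$$
\int_{xB_{5r}}|T_K\langle w,V\rangle|\lesssim_C\sum_{m=0}^{n-1}2^{m-n}\int_{xB_{4^n/2}}|\langle w,V_m\rangle|\le|w|\,|B_{4^n/2}|\,G_l(x),
$$
where the last step uses $w=P_xw$. Divide by $|B_{5r}|$ and note that $|B_{4^n/2}|\lesssim_C|B_{5r}|$.
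\end{proof}

\section{Vertical increments from tangential derivatives}\label{sec:tangential}

\begin{lemma}\label{lem:kernel}
There is a universal constant $C\ge1$ with the following property. For every unit vector $\nu\in\R^4$ and every $r>0$, there are an index $j\in\{1,2,3,4\}$, vectors $w_1,w_2,w_3\in\nu^\perp$ of length at most $C$, and $(C,r)$-kernels $K_1,K_2,K_3$ such that every smooth $f:\H\to\R$ satisfies
\begin{equation}\label{eq:representation}
M_{j,r}D_rf=r\sum_{i=1}^3T_{K_i}X_{w_i}f.
\end{equation}
\end{lemma}

Before proving the lemma, we use it to finish the proof of Proposition~\ref{prop:smooth}.

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Apply Lemma~\ref{lem:direction} to $V=\nabla f$, with the constant $C$ of Lemma~\ref{lem:kernel}. Fix $x\in\H$ and $r\in[4^l,4^{l+1}]$, and apply Lemma~\ref{lem:kernel} with $\nu=\nu_l(x)$. By \eqref{eq:representation} and \eqref{eq:G controls},
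$$
\min_{1\le j\le 4}A_{5r}\big(|M_{j,r}D_rf|\big)(x)\le r\sum_{i=1}^3A_{5r}\big(|T_{K_i}\langle w_i,V\rangle|\big)(x)\lesssim rG_l(x).
$$
The two ends of this inequality do not involve the choices made in Lemma~\ref{lem:kernel}. Integrating over $x$ gives $\Lambda_f(r)/r\lesssim\|G_l\|_1$, and \eqref{eq:G summable} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
We treat $\nu=e_4$ and $r=1$ first, and then apply an automorphism.

\smallskip
\emph{Step 1: a formula on a hyperplane.}
The fields $X_1,X_2,X_3$ are tangent to the subgroup $N=N_4$, on which they are given by
$$
X_1=\partial_1-\tfrac12u_2\partial_z,\qquad X_2=\partial_2+\tfrac12u_1\partial_z,\qquad X_3=\partial_3.
$$
In particular they are divergence free on $N$. For $\tau\in[0,\pi]$, define $\Theta_\tau:N\to N$ by
$$
\Theta_\tau(u,z)=\Big(u\sin\tau,\ z\sin^2\tau+\frac{1-\cos\tau}{2}\Big).
$$
Then $\Theta_0\equiv\0$ and $\Theta_\pi\equiv Z$. Let $F:N\to\R$ be smooth. The chain rule and the identity $\omega(u,u)=0$ give, at the point $(u,z)$,
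$$
\frac{\partial}{\partial\tau}(F\circ\Theta_\tau)=\cos\tau\sum_{i=1}^3u_i\,(X_iF)\circ\Theta_\tau+\Big(2z\cos\tau+\frac12\Big)\sin\tau\;(\partial_zF)\circ\Theta_\tau.
$$
The chain rule also gives $X_i(F\circ\Theta_\tau)=\sin\tau\,(X_iF)\circ\Theta_\tau$. Since $\partial_z=X_1X_2-X_2X_1$, it follows that
\begin{equation}\label{eq:commutator}
\sin\tau\;(\partial_zF)\circ\Theta_\tau=X_1\big((X_2F)\circ\Theta_\tau\big)-X_2\big((X_1F)\circ\Theta_\tau\big).
\end{equation}
Fix a smooth compactly supported probability density $\eta$ on $N$. Multiply the formula for the $\tau$-derivative by $\eta$, integrate over $N\times[0,\pi]$, substitute \eqref{eq:commutator}, and integrate by parts. The result is
\begin{equation}\label{eq:hyperplane}
F(Z)-F(\0)=\sum_{i=1}^3\int_0^\pi\!\!\int_N\psi_{i,\tau}(g)\,(X_iF)(\Theta_\tau g)\ud g\ud\tau,
\end{equation}
where, with $\zeta_\tau=(2z\cos\tau+\frac12)\eta$,
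$$
\psi_{1,\tau}=u_1\eta\cos\tau+X_2\zeta_\tau,\qquad\psi_{2,\tau}=u_2\eta\cos\tau-X_1\zeta_\tau,\qquad\psi_{3,\tau}=u_3\eta\cos\tau.
$$
These functions are supported in a fixed compact set. They and their first derivatives are bounded uniformly in $\tau$.

\smallskip
\emph{Step 2: averaging along a transversal segment.}
The map $(s,g)\mapsto se_4\cdot g$ is a measure-preserving diffeomorphism from $\R\times N$ onto $\H$. For $0<\tau<\pi$, define functions on $\H$ by
$$
H_{i,\tau}(se_4\cdot g)=\chi(s)\,\frac{\psi_{i,\tau}(\Theta_\tau^{-1}g)}{\sin^5\tau},\qquad H_i=\int_0^\pi H_{i,\tau}\ud\tau.
$$
Here $\sin^5\tau$ is the Jacobian of $\Theta_\tau$. Given a smooth $F:\H\to\R$, apply \eqref{eq:hyperplane} to $g\mapsto F(se_4\cdot g)$ and integrate against $\chi(s)\ud s$. This gives
\begin{equation}\label{eq:model}
\int_\R\chi(s)\big(F(se_4\cdot Z)-F(se_4)\big)\ud s=\sum_{i=1}^3\int_\H H_i(y)X_iF(y)\ud y.
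\end{equation}

We claim that the $H_i$ are $(C_0,1)$-kernels for a universal constant $C_0$. The functions $H_{i,\tau}$ are smooth, are supported in a fixed compact set, and satisfy $\|H_{i,\tau}\|_1\lesssim1$. The linear part of the affine map $\Theta_\tau^{-1}$ has norm $1/\sin^2\tau$, so each first-order partial derivative of $H_{i,\tau}$ has $L_1$ norm $\lesssim1/\sin^2\tau$. If $y=(v,t)\in B_1$, then differentiating along the one-parameter subgroup $\lambda\mapsto(\lambda v,\lambda t)$ shows that
$$
\int_\H|H_{i,\tau}(xy)-H_{i,\tau}(x)|\ud x\le\|(X_v+t\partial_z)H_{i,\tau}\|_1\lesssim\frac{\varrho(y)}{\sin^2\tau}.
$$
The left side is also at most $2\|H_{i,\tau}\|_1\lesssim1$, for every $y\in\H$. Therefore, for every $y\in\H$,
$$
\int_\H|H_i(xy)-H_i(x)|\ud x\lesssim\int_0^\pi\min\Big\{1,\frac{\varrho(y)}{\sin^2\tau}\Big\}\ud\tau\lesssim\sqrt{\varrho(y)}.
$$
This proves the claim.

\smallskip
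\emph{Step 3: general $\nu$ and $r$.}
Choose $j$ with $|\nu_j|\ge\frac12$. We need a linear map $W$ of $\R^4$ that preserves $\omega$ and satisfies
$$
We_4=e_j,\qquad w_i:=We_i\in\nu^\perp\ \ (i=1,2,3),\qquad\|W\|+\|W^{-1}\|\lesssim1.
$$
The isometries $u\mapsto(u_3,u_4,u_1,u_2)$ and $u\mapsto(u_1,u_2,u_4,-u_3)$ preserve $\omega$, and some composition of them sends $e_4$ to $e_j$. So it is enough to construct $W$ when $j=4$. In that case put $p_i=\nu_i/\nu_4\in[-2,2]$ and
$$
w_1=e_1-p_1e_4,\qquad w_2=e_2-p_2e_4,\qquad w_3=e_3+p_2e_1-p_1e_2-p_3e_4.
$$
These vectors are orthogonal to $\nu$. We have $\omega(w_1,w_2)=\omega(w_3,e_4)=1$, and $\omega$ vanishes on the other four pairs from $\{w_1,w_2,w_3,e_4\}$. Thus $W$ preserves $\omega$. It has determinant $1$ and bounded entries, so its inverse is bounded too.

The map $\Phi(u,z)=(rWu,r^2z)$ is an automorphism of $\H$ with Jacobian $r^6$, and
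$$
r\varrho(y)\lesssim\varrho(\Phi y)\lesssim r\varrho(y).
$$
Hence the functions $K_i=r^{-6}H_i\circ\Phi^{-1}$ are $(C,r)$-kernels for a universal constant $C$. Given $x\in\H$, apply \eqref{eq:model} to $F(y)=f(x\cdot\Phi y)$. Its left side becomes $M_{j,r}D_rf(x)$. Since $X_iF(y)=r(X_{w_i}f)(x\cdot\Phi y)$, its right side becomes $r\sum_iT_{K_i}X_{w_i}f(x)$. This is \eqref{eq:representation}.
\end{proof}

\begin{remark}
The dimension matters only in \eqref{eq:commutator}, which requires two non-commuting directions inside $\nu^\perp$. In the $3$-dimensional Heisenberg group, $\nu^\perp$ is a line. Theorem~\ref{thm:discrete} is in fact false for $k=1$, by~\cite{NY22}.
\end{remark}

\section{Most segments are nearly monotone}\label{sec:lines}

It remains to prove Proposition~\ref{prop:sets}. We begin with the reason that two-valued functions are special.

\begin{lemma}\label{lem:monotone}
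Let $\phi_0,\phi_1:[-5,5]\to\{0,1\}$ be monotone, and put $\xi=\phi_1-\phi_0$. Then
\begin{equation}\label{eq:monotone}
\int_{-1}^1|\xi(s)|\ud s\le\sum_{q\in\{-3,0,3\}}\bigg|\int_{-2}^2\chi(s)\xi(q+s)\ud s\bigg|.
\end{equation}
\end{lemma}

\begin{proof}
If $\phi_0$ and $\phi_1$ are both nondecreasing or both nonincreasing, then they are indicators of nested sets. So $\xi$ does not change sign, and the term $q=0$ suffices. Otherwise $\xi$ is monotone, with values in $\{-1,0,1\}$. If $\xi$ vanishes on $[-1,1]$, there is nothing to prove. If it takes the value $1$ or $-1$ at a point of $[-1,1]$, then it takes that value on all of $[1,5]$ or on all of $[-5,-1]$. One of the terms $q=\pm3$ then equals $\int\chi\ge2$, while the left side is at most $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sets}]
Let $S_{j,r}\subseteq\H$ be the union of all runs of $\one_E$ on $j$-lines that have length at most $10r$. Put $\sigma(r)=\sum_{j=1}^4|S_{j,r}|$, which is nondecreasing in $r$. A run of length $\lambda$ contributes
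$$
\lambda\sum_{l\ge0:\ 10\cdot4^{l+1}\ge\lambda}4^{-l}\lesssim1
$$
to the sum over $l$ below, and no line has more runs than jumps. Integrating over lines therefore gives
\begin{equation}\label{eq:short runs}
\|\sigma\|_*\le\sum_{l=0}^\infty4^{-l}\sigma(4^{l+1})\lesssim\Per(E).
\end{equation}

Fix $r\ge1$ and $j$, and write
$$
h=D_r\one_E,\qquad\beta_j(x)=\one_{S_{j,r}}(x)+\one_{S_{j,r}}\big(xZ^{r^2}\big).
$$
Consider a segment of length $10r$ on a $j$-line. All but finitely many of the points between its first and last jumps belong to $S_{j,r}$. If we redefine $\one_E$ on that stretch to be $0$, and also adjust it at finitely many points, then at most two jumps remain, at the ends of the stretch. If two remain, we use the value $1$ on the stretch instead, and none remain. Thus, up to a finite set, $\one_E$ agrees with a monotone $\{0,1\}$-valued function on the part of the segment outside $S_{j,r}$.

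Given $p\in\H$, apply this to the segments centered at $p$ and at $pZ^{r^2}$. We find that the function $s\mapsto h(p\cdot rse_j)$ is within distance $\int_{-5}^5\beta_j(p\cdot rse_j)\ud s$, in $L_1[-5,5]$, of a function $\xi$ as in Lemma~\ref{lem:monotone}. Each of the four integrals in \eqref{eq:monotone} is $1$-Lipschitz in $\xi\in L_1[-5,5]$, so
$$
\int_{-1}^1|h(p\cdot rse_j)|\ud s\le\sum_{q\in\{-3,0,3\}}|M_{j,r}h(p\cdot rqe_j)|+4\int_{-5}^5\beta_j(p\cdot rse_j)\ud s.
$$
Integrate this over $p\in xB_{2r}$. The set $B_{2r}\cdot rse_j$ contains $B_r$ when $|s|\le1$, and it is always contained in $B_{(2+|s|)r}$. Hence
$$
2\int_{xB_r}|h|\le3\int_{xB_{5r}}|M_{j,r}h|+40\int_{xB_{7r}}\beta_j.
$$
This holds for every $j$, so
$$
A_r(|h|)(x)\lesssim\min_{1\le j\le4}A_{5r}\big(|M_{j,r}h|\big)(x)+\sum_{j=1}^4A_{7r}\beta_j(x).
$$
Integrating over $x\in\H$ gives $\vv_E(r)=\|h\|_1\lesssim\Lambda_{\one_E}(r)+\sigma(r)$. Together with \eqref{eq:short runs}, this proves Proposition~\ref{prop:sets}. The proofs of Theorems~\ref{thm:continuous} and~\ref{thm:discrete} are now complete.
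\end{proof}

\section{Historical comments and directions for further research}\label{sec:history}

Cheeger and Kleiner proved that the Heisenberg group has no bi-Lipschitz embedding into $L_1$, first through sets of finite perimeter~\cite{CK10a} and then through monotonicity along horizontal lines~\cite{CK10b}. Cheeger, Kleiner and Naor~\cite{CKN11} made this quantitative. Analogues of Theorem~\ref{thm:discrete} in $L_p$ for $p>1$ were obtained in~\cite{ANT13,LaN14}, and by another method in~\cite{FO20}. The endpoint $p=1$ is due to~\cite{NY18}, and the sharp result for $k=1$ is due to~\cite{NY22}.

Several ingredients of our proof come from earlier work.
\begin{itemize}
\item The use of cellular sets and the coset argument in Section~\ref{sec:reductions} follow~\cite{NY18}. The need for $k\ge2$ also has the same origin as in~\cite{NY18} and~\cite{CLY22}: a vertical hyperplane contains a smaller Heisenberg group.
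\item Sorting the runs on horizontal lines by length, and charging their total number to the perimeter as in \eqref{eq:short runs}, is the device of~\cite{CKN11}. We use it in four directions only, and need no classification or stability theorem for monotone sets.
\item The observation that opens Section~\ref{sec:overview} underlies the blow-up theorem of Franchi, Serapioni and Serra Cassano~\cite{FSSC01}. Measuring the oscillation of a normal by the defect in the triangle inequality goes back to De Giorgi's excess.
\item The closest precedent that we know for Lemma~\ref{lem:direction} is the work of Ayoush, Stolyarov and Wojciechowski~\cite{ASW21}. They telescope the $L_1$ norms of a vector-valued martingale, and show that its increments are nearly parallel to its current value wherever the norm barely grows. Stolyarov~\cite{Sto22} carried this approach over to Euclidean space.
\item Formula \eqref{eq:hyperplane} is a variant of the classical integral representations obtained by differentiating a mollifier in its scale parameter; see~\cite{FS82} for such arguments on homogeneous groups.
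\end{itemize}
What we add is the way these fit together. Inequality \eqref{eq:pythagoras} supplies the exponent $2$ directly in $L_1$, and a single average along a segment links it to the vertical perimeter of a set.

Our argument is scalar, as is that of~\cite{NY18}. It does not address the question, raised there, of an endpoint inequality for functions with values in a uniformly convex space. It would also be interesting to know whether some variant of \eqref{eq:pythagoras} leads to a short proof of the $3$-dimensional theorem of~\cite{NY22}.

\end{document}
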